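\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\ol}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

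\begin{document}
\title[Zeta functions of orders]{Zeta functions of orders in $\Z^n$ and in number rings - the failure of uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n\geq 10$, the number of subrings of index $p^{17}$ in $\Z^n$ is not given by finitely many polynomials in the prime~$p$. Hence the subring zeta function of $\Z^n$ is not finitely uniform. The same holds for the zeta function counting the orders of any number field of degree at least~$10$. The obstruction is Ramanujan's $\tau$-function, which we exhibit explicitly at non-split primes of inertia degree~$10$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\mcO$ be a commutative ring which is free of finite rank over $\Z$ or over $\Zp$. An \emph{order} in $\mcO$ is a subring of finite index containing~$1$. Writing $a_m(\mcO)$ for the number of orders of index $m$, one obtains the \emph{zeta function of orders}
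$$\eta_{\mcO}(s)=\sum_{m=1}^\infty a_m(\mcO)m^{-s}.$$
The main examples are the ring of integers $\mcO_K$ of a number field $K$ and the ring $\Z^n$ with componentwise multiplication. For these, $\eta_\mcO$ is the product over all primes $p$ of the series
$$\eta_{\mcO,p}(s)=\sum_{k=0}^\infty a_{p^k}(\mcO)p^{-ks}=\eta_{\mcO\otimes\Zp}(s).$$
Each of them is rational in $p^{-s}$, by the method of \cite{GSS}; see also \cite{KMT}. If $K$ has degree $n$, then $\eta_{\mcO_K}$ and $\eta_{\Z^n}$ share their factors at the primes that split completely in~$K$.

One calls $\eta_\mcO$ \emph{finitely uniform} if there is a finite subset of $\Q(X,Y)$ such that every $\eta_{\mcO,p}(s)$ equals $W(p,p^{-s})$ for some $W$ in it. Whether $\eta_{\Z^n}$ has this property is asked in \cite{AKKM}, and it has been conjectured that $a_{p^k}(\Z^n)$ is a polynomial in $p$ for all $n$ and $k$; see \cite{MR}. Our main result answers the question and refutes the conjecture.

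\begin{thm}\label{thm:main}
Let $n\geq 10$, and let $\mcO$ be $\Z^n$ or the ring of integers of a number field of degree~$n$. There is no finite subset of $\Q(X)$ such that, for almost all primes $p$, the number $a_{p^{17}}(\mcO)$ is the value at $p$ of one of its elements. In particular, $\eta_\mcO$ is not finitely uniform.
\end{thm}

The proof shows that this remains true if $p$ is restricted to the primes that split completely in any given number field. The cause is Ramanujan's function $\tau$, defined by $\sum_m\tau(m)q^m=q\prod_{m\geq1}(1-q^m)^{24}$. At non-split primes we determine its contribution exactly.

\begin{thm}\label{thm:nonsplit}
There is a finite subset $\mathcal{S}\subset\Q[X]$ with the following property. For almost all $p$ and every finite extension $R$ of $\Zp$ of inertia degree $10$ and ramification index $e\neq2$, there is $S\in\mathcal S$ such that
$$a_{p^{17}}(R)=S(p)+\tau(p)\cdot\begin{cases}p^6\,\dfrac{p^4-1}{p-1}&\text{if }e=1,\\[2ex] p^8\,\dfrac{p^{10}-1}{p-1}&\text{if }e\geq3.\end{cases}$$
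\end{thm}

All earlier computations known to us point towards uniformity. Formulae in rank $3$ are due to Datskovsky and Wright \cite{DW}, and in rank $4$ to Nakagawa \cite{Nakagawa}. For arbitrary $n$, polynomial formulae for $a_{p^k}(\Z^n)$ were found by Liu \cite{Liu} for $k\leq5$ and by Atanasov, Kaplan, Krakoff and Menzel \cite{AKKM} for $k\leq 8$. Mishra and Ray \cite{MR} treated $k=9$ up to a single term. For nilpotent groups, on the other hand, finite uniformity can fail \cite{duS}. Recently du Sautoy and Lee \cite{duSL} showed that the local normal zeta functions of the free nilpotent group of class $8$ on two generators are not given by rational functions on residue classes.

\subsection{Methodology}
We start from the way in which Schein and Voll \cite{SV} count normal subgroups of the Heisenberg group over a finite extension $R$ of~$\Zp$. They sort $\Zp$-lattices in $R$ by their position relative to the flag of powers of the maximal ideal. The multiplication of $R$ enters only through the symmetric forms $(x,y)\mapsto\alpha(xy)$, for linear functionals~$\alpha$. On the residue field these forms are nonsingular whenever $\alpha\neq0$; see \cite[Lemma~3.3]{SV}. This makes inert primes the simplest ones, and it lets them handle ramified primes by comparison with inert ones.

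The same forms decide whether a lattice is closed under multiplication. In inertia degree $10$ and index $p^{17}$, their nonsingularity leaves only four possible positions relative to the flag. Three of them make finitely uniform contributions. The fourth counts points over $\F_{p^{10}}$ on intersections of two quadrics in $\PP^3$. It thus involves the tenth moment of the Frobenius traces of elliptic curves, in which Birch \cite{Birch} found~$\tau(p)$. This proves Theorem~\ref{thm:nonsplit}.

At split primes the forms can degenerate, and many more positions occur. We work modulo $p-1$, where a torus action reduces the problem to counting filtrations of $\Fp^n$. This step is in the spirit of Evseev's reduced zeta functions \cite{Evseev}. The filtrations form a variety with an action of the symmetric group $S_n$, and its twists correspond to the unramified decomposition types. For $n=10$, the twist by a $9$-cycle corresponds to $\F_{p^9}\times\Fp$, to which the inert computation still applies. As a $9$-cycle has $3$-power order, this determines the multiplicity of $\tau$ at split primes modulo~$3$, and it is nonzero. A dimension estimate then takes us from $n=10$ to all $n\geq10$.

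\subsection{Outlook}
The uniformity question remains open for $5\leq n\leq9$, and we do not claim that $p^{17}$ is the first index at which polynomiality fails. In Theorem~\ref{thm:nonsplit}, the case $e=2$ carries one further linear condition, which we have not evaluated. It would also be interesting to know whether modular $L$-functions affect the poles of $\eta_{\Z^n}$.

\section{Preliminaries}
Throughout, $p\geq5$ is a prime, and finitely many primes may be discarded at any point. We write $[m]=\{1,\dots,m\}$, and $\binom{m}{c}_p$ for the Gaussian binomial coefficient. For subspaces $U,U'$ of an algebra, $UU'$ is the span of the products. Varieties may be reducible. For a variety $Y$ over $\Q$, the number $|Y(\Fp)|$ is defined for almost all $p$ by choosing a model.

\subsection{Functions of the prime}
Consider a quantity that depends on $p$, and possibly on further choices. We call it \emph{finitely uniform} if there is a finite subset of $\Q(X)$ such that, for almost all $p$, each of its values is the value at $p$ of an element of that subset. Sums and products of boundedly many such quantities are again finitely uniform. We write $u\approx u'$ if $u-u'$ is finitely uniform. If $\eta_\mcO$ is finitely uniform, then so is each coefficient $a_{p^k}(\mcO)$, as one sees by expanding in~$Y$.

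An integer-valued function $u$ is \emph{negligible} on a set of primes if there are $D\in\N$ and a finite set $\Sigma\subset\Z$ such that, for almost all $p$ in the set, $Du(p)$ is congruent modulo $p-1$ to an element of~$\Sigma$. If no set is named, we mean all primes. A rational function with integer values at infinitely many integers is a polynomial. Hence integer-valued finitely uniform functions are negligible.

\subsection{Multiplicative sequences}
Let $A$ be an \'etale algebra of dimension $m$ over a field. A \emph{multiplicative sequence} in $A$ is a sequence $(A_i)_{i\geq0}$ of subspaces such that
$$1\in A_0,\qquad A_iA_j\subseteq A_{i+j},\qquad A_i=A\text{ for large }i.$$
We write $W_i$ for the orthogonal complement of $A_i$ under the trace form and put $\lambda_i=\dim W_i$. Then $A_iW_{i+j}\subseteq W_j$. The \emph{colength} of the sequence is $\sum_{i\geq0}\lambda_i$, and its \emph{type} is $\lambda=(\lambda_1,\lambda_2,\dots)$, with trailing zeros omitted. Note that $A_0$ is a subalgebra and each $A_i$ is an $A_0$-module.

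The sequence is \emph{connected} if $A_0=\la1\ra$. It is a \emph{filtration} if $1\in A_1$ or, equivalently, if it is increasing. For $A$ over $\Fp$, we let $\phi_k(A)$ be the number of filtrations of colength~$k$.

For $w\in A$, put $B_w(x,y)=\Tr(wxy)$. These are the forms used in \cite{SV}. The rank of $B_w$ is $\dim wA$. In particular, $B_w$ is nonsingular if $A$ is a field and $w\neq0$.

\begin{lem}\label{lem:rank}
If $w\in W_{i+j}$, then $\lambda_i+\lambda_j$ is at least the rank of $B_w$.
\end{lem}
\begin{proof}
We have $wA_i\subseteq W_j$ and $\dim wA_i\geq\dim wA-\lambda_i$.
\end{proof}

\begin{lem}\label{lem:oneform}
Fix $m\geq2$ and a type $\lambda=(\lambda_1,\dots,\lambda_r)$. Let $j\geq1$ be minimal with $\lambda_j<m-1$, and suppose that $\lambda_{2j}\leq1$. Then the number of connected filtrations of type $\lambda$ on an $m$-dimensional \'etale $\Fp$-algebra $A$ is finitely uniform. In particular, this holds if $\lambda_2\leq1$.
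\end{lem}
\begin{proof}
For an increasing sequence of these dimensions starting with $\la1\ra$, the condition $A_iA_{i'}\subseteq A_{i+i'}$ is automatic unless $i,i'\geq j$. If $\lambda_{2j}=0$, we are therefore counting flags.

Otherwise $W_{2j}=\dots=W_r=\la w\ra$ with $\Tr w=0$. For fixed $w$, the conditions say that $B_w(A_i,A_{r-i})=0$ for $0\leq i\leq r$. Choose the $A_i$ in increasing order. For $i\leq r/2$ we choose a totally isotropic subspace containing $A_{i-1}$. For $i>r/2$ we choose any subspace between $A_{i-1}$ and the $B_w$-orthogonal of $A_{r-i}$. Sort the choices by the dimensions of their intersections with the radical. By the classical counts of subspaces and of totally isotropic subspaces, the total is one of finitely many polynomials in $p$. For given $p$ it depends only on the rank of $B_w$ and the discriminant of its nonsingular part.

It remains to count the $w$ with given invariants. Fix the factor $A'=wA$ of $A$, of dimension $m'$ say. The discriminant is the norm $\Nm(w)$ from $A'$ times the discriminant of~$A'$. The number of units of $A'$ of trace zero is finitely uniform, by inclusion-exclusion. Let $\chi$ be the quadratic character of $\Fp$, and $g$ its Gauss sum. Detecting the trace condition with additive characters and using the Hasse--Davenport relation gives
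$$\sum_{w\in A'^{\times},\ \Tr w=0}\chi(\Nm(w))=\pm\frac{g^{m'}}{p}\sum_{x\in\Fp^\times}\chi(x)^{m'}.$$
This is $0$ for odd $m'$ and $\pm(p-1)p^{m'/2-1}$ for even $m'$, so it is finitely uniform too.
\end{proof}

We also need the linear version of Kneser's theorem, due to Hou, Leung and Xiang \cite{HLX}. Let $U,U'$ be nonzero $\Fp$-subspaces of a finite field, and let $H$ be the subfield of all $x$ with $xUU'\subseteq UU'$. The theorem states that $\dim UU'\geq\dim U+\dim U'-\dim H$. Taking $H$ to be the stabilizer of $U^2$, and replacing both subspaces by $HU$, we get
\begin{equation}\label{equ:kneser}
\dim U^2\geq2\dim HU-\dim H.
\end{equation}

\subsection{Pencils of quadrics}
For an elliptic curve $\mathcal E$ over $\Fp$, put $t(\mathcal E)=p+1-|\mathcal E(\Fp)|$. Let $M_j=\sum_{\mathcal E}t(\mathcal E)^j/|\Aut\mathcal E|$, summed over isomorphism classes over $\Fp$. By the Eichler--Selberg trace formula, $M_j$ is a polynomial in $p$ for $j\leq9$, while
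\begin{equation}\label{equ:birch}
M_{10}=42p^6-90p^4-75p^3-35p^2-9p-1-\tau(p);
\end{equation}
cf.~\cite{Birch}.

A \emph{pencil} is a $2$-dimensional space $P$ of quadratic forms in four variables over~$\Fp$. Let $Z_P\subset\PP^3$ be its base locus. Let $\nu_f(P)$ be the number of points of $Z_P(\F_{p^f})$ that lie on no plane defined over~$\Fp$.

\begin{lem}\label{lem:pencils}
With sums over all pencils, we have
$$\frac{1}{|\PGL_4(\Fp)|}\sum_P\nu_{10}(P)\approx\tau(p),\qquad\frac{1}{|\PGL_4(\Fp)|}\sum_P|Z_P(\Fp)|\,\nu_9(P)\approx-\tau(p).$$
\end{lem}
\begin{proof}
Points of degree at most $3$ lie on rational planes, so only the degrees $5$, $9$ and $10$ matter. A plane section of $Z_P$ is cut out by two conics and has at most four isolated points. A $2$-dimensional component of $Z_P$ is defined by the common factor of the forms in $P$, so it is a rational plane. Hence a point of degree at least $5$ on $Z_P$ lies on a rational plane if and only if it lies on a geometric component of $Z_P$ that is contained in a rational plane.

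Suppose first that the discriminant of $P$, a binary quartic, has four distinct roots. This is equivalent to $Z_P$ being a smooth complete intersection curve; see \cite{Reid}. The $\PGL_4(\Fp)$-orbits of such pencils correspond to the isomorphism classes of pairs $(C,\mathcal L)$, where $C$ is a curve of genus one and $\mathcal L$ is a divisor class of degree~$4$. The stabilizer is $\Aut(C,\mathcal L)$. Each $C$ is isomorphic to its Jacobian $\mathcal E$. It has $|\mathcal E(\Fp)|$ classes of degree $4$ and $|\mathcal E(\Fp)|\,|\Aut\mathcal E|$ automorphisms. With $n_f=|\mathcal E(\F_{p^f})|$, these pencils therefore contribute
$$\sum_{\mathcal E}\frac{n_{10}-n_2}{|\Aut\mathcal E|}\qquad\text{and}\qquad\sum_{\mathcal E}\frac{n_1(n_9-n_3)}{|\Aut\mathcal E|}$$
to the two expressions. Now $n_f$ is a polynomial in $p$ and $t=t(\mathcal E)$, with leading term $-t^f$ in~$t$. By \eqref{equ:birch}, the contributions differ from $\tau(p)$ and $-\tau(p)$, respectively, by polynomials.

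Now consider the remaining pencils. Over $\ol{\F}_p$, a pair of quadratic forms is determined up to equivalence by its elementary divisors and minimal indices; cf.~\cite{Waterhouse}. Here the elementary divisors involve at most three points of $\PP^1$, which a change of basis of $P$ moves into $\{0,1,\infty\}$. So there are boundedly many geometric orbits. The stabilizers are defined by equations of bounded degree and thus have boundedly many components. By Lang's theorem there are boundedly many $\PGL_4(\Fp)$-orbits. The orders of their stabilizers are finitely uniform, since this is true for connected linear algebraic groups of bounded dimension.

For such a pencil, $Z_P$ is either the union of a plane and a line, or a singular quartic curve of arithmetic genus one. In the second case no component is a plane cubic, for its plane would lie in $Z_P$. So there are at most four components, each a plane or a rational curve. By the first paragraph, $|Z_P(\Fp)|$, $\nu_9(P)$ and $\nu_{10}(P)$ are finitely uniform. Hence so is the total contribution of these pencils.
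\end{proof}

\subsection{Galois representations}\label{subsec:galois}
Let $\ell=11$ and $\Gamma=\Gal(\ol\Q/\Q)$. Let $\Gamma_\infty$ be the kernel of the $\ell$-adic cyclotomic character. Write $\mcG$ for the ring of $\ol\Q_\ell$-linear combinations of characters of continuous $\ell$-adic representations of $\Gamma$ that are unramified almost everywhere. We evaluate elements of $\mcG$ at geometric Frobenius elements, and so regard them as functions of almost all~$p$. By Chebotarev's theorem this loses no information. The ring $\mcG$ contains the function $p\mapsto|Y(\Fp)|$ for every variety $Y$ over $\Q$, by the Grothendieck--Lefschetz formula.

By Deligne \cite{Deligne}, $\tau$ is the character of a $2$-dimensional representation~$V$. It is Hodge--Tate, with two weights that differ by $11$; see \cite{Faltings1}. Its image contains $\SL_2(\Z_\ell)$; see \cite{SD}. As $\SL_2(\Z_\ell)$ is perfect, it lies in the image of $\Gamma_\infty$. So $V$ is absolutely irreducible on every open subgroup of $\Gamma_\infty$.

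For a semisimple representation $\rho$ of $\Gamma$, the dimension of $\Hom_{\Gamma'}(V,\rho)$ is the same for all sufficiently small open subgroups $\Gamma'\leq\Gamma_\infty$. Call it $\mu(\rho)$. This extends to a linear map $\mu:\mcG\to\ol\Q_\ell$. Thus $\mu(u)$ is the coefficient of $\tau$ when $u$ is expanded in irreducible characters of a small $\Gamma'$. For example, $\mu(1)=0$ and $\mu(p^j\tau(p))=1$. We write $\mu(Y)$ for the value of $\mu$ on $p\mapsto|Y(\Fp)|$.

\begin{lem}\label{lem:mu}
\begin{enumerate}
\item Let $u\in\mcG$ be integer-valued, and negligible on the primes that split completely in some number field $L$. Then there is a constant $\kappa$ such that $\mu(uu')=\kappa\mu(u')$ for all $u'\in\mcG$. In particular, $\mu(u)=0$.
\item If $Y$ is a variety over $\Q$ of dimension at most $10$, then $\mu(Y)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We may assume that $L$ is Galois over $\Q$. Let $D$ and $\Sigma$ be as in the definition of negligibility, and let $\gamma\in\Gamma_\infty$ fix~$L$. By Chebotarev's theorem there is a sequence of distinct primes $p$, split in $L$, along which $u(p)\to u(\gamma)$ and $p\to1$ in the $\ell$-adic topology. It follows that $Du(\gamma)\in\Sigma$. Being continuous, $u$ is equal to a constant $\kappa$ on an open subgroup of $\Gamma_\infty$.

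(2) By resolution of singularities and induction on the dimension, we may assume that $Y$ is smooth and projective. Any irreducible constituent $\rho$ of its cohomology is Hodge--Tate, with weights in an interval of length $10$; see \cite{Faltings2}. Suppose that $M=\Hom_{\Gamma'}(V,\rho)\neq0$, where we may take $\Gamma'$ normal in~$\Gamma$. Then $M$ is a $\Gamma$-subrepresentation of $V^*\otimes\rho$, so it is Hodge--Tate. The evaluation map $V\otimes M\to\rho$ is injective and $\Gamma$-equivariant. Hence $\rho$ has two weights that differ by $11$, a contradiction.
\end{proof}

\section{Computation of the numbers $a_{p^{17}}$}
\subsection{The set-up}
Let $A$ be an \'etale $\Fp$-algebra of dimension $m$. Put
\begin{equation}\label{equ:N}
N_{d,c}(A)=\sum_{1\in U\subseteq A,\ \dim U=d}\binom{m-\dim U^2}{c}_p.
\end{equation}
This is the number of connected filtrations of type $(m-d,c)$: take $A_1=U$, and let $A_2$ be any subspace of codimension $c$ containing $U^2$. For $c\leq1$ it is finitely uniform, by Lemma~\ref{lem:oneform}.

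\begin{lem}\label{lem:nine}
Let $U$ be a subspace of $\F_{p^9}$ containing $1$, of dimension $d\leq5$. Then $\dim U^2\geq2d-1$, unless $U=\F_{p^3}$. For $d\leq3$ and every $h$, the number of such $U$ with $\dim U^2=h$ is finitely uniform.
\end{lem}
\begin{proof}
The first claim follows from \eqref{equ:kneser}, as $H$ is one of $\Fp$, $\F_{p^3}$ and $\F_{p^9}$. For $d\leq2$ it gives $\dim U^2=2d-1$, and the second claim follows. For $d=3$ and $U\neq\F_{p^3}$ we have $h\in\{5,6\}$. The two corresponding numbers are determined by two independent linear equations. One is given by the total number of subspaces, and the other by \eqref{equ:N} for the finitely uniform quantity $N_{3,1}(\F_{p^9})$.
\end{proof}

\begin{pro}\label{pro:N}
For $A=\F_{p^{10}}$ and for $A=\F_{p^9}\times\Fp$, the numbers $N_{2,0}(A)$, $N_{3,1}(A)$ and $N_{5,3}(A)$ are finitely uniform. Moreover,
$$N_{4,2}(\F_{p^{10}})\approx\frac{p^4-1}{p-1}\,\tau(p),\qquad N_{4,2}(\F_{p^9}\times\Fp)\approx-p^3\tau(p).$$
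\end{pro}
\begin{proof}
We have already dealt with $N_{2,0}$ and $N_{3,1}$. A subspace $U$ contributes to $N_{5,3}$ only if $\dim U^2\leq7$. In $\F_{p^{10}}$ this forces $U=\F_{p^5}$, by \eqref{equ:kneser}. In $\F_{p^9}\times\Fp$, let $U'$ be the projection of $U$ to $\F_{p^9}$. Either $\dim U'=5$, or $\dim U'=4$ and $U=U'\times\Fp$. Lemma~\ref{lem:nine} gives $\dim U^2\geq9$ and $\dim U^2\geq8$, respectively. So $N_{5,3}=0$ in this case.

Now let $\dim U=4$. Both $\mathrm{Sym}^2U$ and $A$ have dimension $10$. Hence the multiplication map $\mathrm{Sym}^2U\to A$ has a kernel of dimension $10-\dim U^2$. Therefore $N_{4,2}(A)$ also counts the pairs consisting of $U$ and a $2$-dimensional subspace of this kernel.

Identify $U$ with the space of linear forms on $\PP^3$, in one of $|\GL_4(\Fp)|$ ways. We find that $|\GL_4(\Fp)|\,N_{4,2}(A)$ is the number of triples $(P,z,v)$ of the following kind: $P$ is a pencil, $z\in Z_P(A)$ is a point at which no nonzero linear form over $\Fp$ vanishes, and $v$ is a linear form over $\Fp$ whose value at $z$ is a unit. Here $v$ corresponds to $1\in U$, and the identification is recovered as $v'\mapsto v'(z)/v(z)$.

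If $A=\F_{p^{10}}$, there are $\nu_{10}(P)$ choices of $z$ and $p^4-1$ choices of~$v$. The first formula follows from Lemma~\ref{lem:pencils}.

Let $A=\F_{p^9}\times\Fp$. The subspaces $U'\times\Fp$ with $\dim U'=3$ make a finitely uniform contribution to \eqref{equ:N}, by Lemma~\ref{lem:nine}. All other $U$ project injectively to $\F_{p^9}$. They correspond to the points $z=(z',z_0)$ such that $z'$ is counted by $\nu_9(P)$ and $z_0\in Z_P(\Fp)$. The only condition on $v$ is then $v(z_0)\neq0$, which leaves $p^4-p^3$ choices. Lemma~\ref{lem:pencils} gives the second formula.
\end{proof}

\subsection{The non-split case}
\begin{proof}[Proof of Theorem~\ref{thm:nonsplit}]
Let $\mfm=\pi R$ be the maximal ideal of $R$, with $\pi=p$ if $e=1$. Use $\pi^i$ to identify $\mfm^i/\mfm^{i+1}$ with $E=\F_{p^{10}}$. Given an order $\Lambda$ of index $p^{17}$, let $A_i\subseteq E$ be the image of $\Lambda\cap\mfm^i$. This is a multiplicative sequence of colength $17$, and it is a filtration if $e=1$.

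The degree of the subfield $A_0$ divides both $10$ and $17$. Hence $A_0=\Fp$ and $\sum_{i\geq1}\lambda_i=8$. All nonzero forms $B_w$ on $E$ are nonsingular. By Lemma~\ref{lem:rank}, if $i\geq2$ and $\lambda_i>0$, then $\lambda_1+\lambda_{i-1}\geq10$. It follows that $\lambda_i=0$ for $i\geq3$, so $\mfm^3\subseteq\Lambda$. It also follows that the pair $(d,c)=(\dim A_1,\lambda_2)$ belongs to
$$\mathcal T=\{(2,0),(3,1),(4,2),(5,3)\}.$$

Conversely, fix subspaces $A_1$ and $A_2$ with $(d,c)\in\mathcal T$ and $A_1^2\subseteq A_2$, and with $1\in A_1$ if $e=1$. The orders giving rise to them are the groups $\Zp+I$, where $I$ is a subgroup with $\mfm^3\subseteq I\subseteq\mfm$ that contains $p$ and has graded pieces $A_1$ and~$A_2$. Indeed, every such $I$ is closed under multiplication, since the product of two of its elements lies in $\mfm^2$ and has its class in~$A_1^2$.

Let $\tilde A_i$ be the preimage of $A_i$ in $\mfm^i$. Then $\tilde A_1/\tilde A_2$ is an $\Fp$-vector space of dimension $d+c$. The groups $I$ correspond to those complements to $\mfm^2/\tilde A_2$ in this space that contain the class of~$p$. For $e\geq3$ that class is zero, and there are $p^{dc}$ complements. For $e=1$ it lies outside $\mfm^2/\tilde A_2$, and there are $p^{(d-1)c}$.

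The group $E^\times$ acts on the pairs with $A_1^2\subseteq A_2$ by $(A_1,A_2)\mapsto(xA_1,x^2A_2)$. So dropping the condition $1\in A_1$ multiplies their number by $(p^{10}-1)/(p^d-1)$. Altogether,
$$a_{p^{17}}(R)=\sum_{(d,c)\in\mathcal T}N_{d,c}(E)\cdot\begin{cases}p^{(d-1)c}&\text{if }e=1,\\[1ex] p^{dc}\,\dfrac{p^{10}-1}{p^d-1}&\text{if }e\geq3.\end{cases}$$
Now apply Proposition~\ref{pro:N}. The remainder term is an integer and is finitely uniform, so it is given by finitely many polynomials.
\end{proof}

The restriction on types survives the addition of one factor $\Fp$.

\begin{pro}\label{pro:nineone}
We have $\phi_{17}(\F_{p^9}\times\Fp)\approx-p^3\tau(p)$.
\end{pro}
\begin{proof}
The subalgebra $A_0$ is either $\la1\ra$ or $E'\times\Fp$ for a subfield $E'$ of $\F_{p^9}$.

In the second case the filtration is the product of $\Fp$ with a filtration of $\F_{p^9}$ of colength~$17$. The degree of $E'$ divides $9$ and $17$, so $E'=\Fp$ and $\sum_{i\geq1}\lambda_i=9$. By Lemma~\ref{lem:rank} the type is $(9-d,d)$ with $1\leq d\leq4$. By Lemma~\ref{lem:nine}, the numbers $N_{d,d}(\F_{p^9})$ are finitely uniform for $d\leq3$, and $N_{4,4}(\F_{p^9})=0$.

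In the first case $\sum_{i\geq1}\lambda_i=8$. A nonzero element $w$ of trace zero has a nonzero component in $\F_{p^9}$, so $B_w$ has rank at least~$9$. By Lemma~\ref{lem:rank} the type is $(10-d,c)$ with $(d,c)\in\mathcal T$. The claim follows from Proposition~\ref{pro:N}.
\end{proof}

\subsection{The split case}
We first pass from orders to filtrations. We use the following form of the Ax--Kochen principle; see \cite[Section~8]{DL} and \cite[Section~9]{CL}. For a fixed formula in the Denef--Pas language of valued fields, the subsets of $\Zp^N$ and of $\Fp[[T]]^N$ that it defines have the same Haar measure for almost all~$p$.

\begin{lem}\label{lem:torus}
For all $n$ and $k$, the function $a_{p^k}(\Z^n)-\phi_k(\Fp^n)$ is negligible.
\end{lem}
\begin{proof}
Let $\mathfrak o$ be $\Zp$ or $\Fp[[T]]$. Consider the $n\times n$ matrices over $\mathfrak o$ whose determinant has valuation $k$ and whose columns span a unital $\mathfrak o$-subalgebra of $\mathfrak o^n$. They are defined by a fixed formula. Each subalgebra of index $p^k$ accounts for a set of measure $p^{-kn}\prod_{i=1}^n(1-p^{-i})$. So, for almost all $p$, the number $a_{p^k}(\Z^n)$ equals the number of unital $\Fp[[T]]$-subalgebras of codimension $k$ in $A[[T]]$, where $A=\Fp^n$.

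These subalgebras contain $T^kA[[T]]$. They are permuted by $\Fp^\times$, with $x$ acting by $T\mapsto xT$. A subalgebra fixed by an element $x$ of order at least $k$ is graded, because $1,x,\dots,x^{k-1}$ are distinct. Hence $k!$ times the number of non-graded subalgebras is divisible by $p-1$. The graded ones are the $\prod_iA_iT^i$ for filtrations $(A_i)$ of colength~$k$.
\end{proof}

\begin{exm}
The algebra $\Fp^3$ has $p+1$ connected filtrations of colength $3$, all of type~$(1)$. It has three others, in which $A_0=A_1=A_2$ is a subalgebra of dimension~$2$. So $\phi_3(\Fp^3)=p+4$. This agrees with the coefficient of $p^{-3s}$ in the known formula (cf.~\cite{Liu})
$$\eta_{\Z^3,p}(s)=\frac{(1+p^{-s})^2}{(1-p^{-s})(1-p^{1-3s})}.$$
\end{exm}

The filtrations of colength $k$ of the split algebra of rank $n$ form a closed subscheme of a finite union of flag schemes over~$\Z$. Thus $\phi_k(\Fp^n)$ belongs to the ring $\mcG$ of Section~\ref{subsec:galois}.

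\begin{pro}\label{pro:ten}
The number $\mu(\phi_{17}(\Fp^{10}))$ is an integer congruent to $-1$ modulo~$3$.
\end{pro}
\begin{proof}
Let $X$ be the scheme just described, for $n=10$ and $k=17$. Let $\sigma\in S_{10}$ be a $9$-cycle, acting on $X$ by permuting coordinates. The composite of $\sigma$ and Frobenius on $\ol\F_p^{10}$ has fixed algebra $\F_{p^9}\times\Fp$. By Galois descent, its fixed points on $X(\ol\F_p)$ are the filtrations of that algebra of colength~$17$.

For a ninth root of unity $\omega$, let $u_\omega$ be the virtual character of $\Gamma$ on the $\omega$-eigenspace of $\sigma$ in $\sum_i(-1)^iH^i(X_{\ol\Q},\ol\Q_\ell)$. The Grothendieck--Lefschetz formula gives
$$\phi_{17}(\Fp^{10})=\sum_\omega u_\omega(p),\qquad\phi_{17}(\F_{p^9}\times\Fp)=\sum_\omega\omega\,u_\omega(p)$$
for almost all~$p$. Each $\mu(u_\omega)$ is an integer. By Proposition~\ref{pro:nineone} and Lemma~\ref{lem:mu}(1), we have $\sum_\omega\omega\,\mu(u_\omega)=-1$. Reduce this equation modulo the prime above $3$ in the ninth cyclotomic field, where every $\omega$ becomes~$1$.
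\end{proof}

Let $\psi_{m,k}(p)$ be the number of connected filtrations of $\Fp^m$ of colength~$k$. The next result is needed only for $n>10$. We prove it in Section~\ref{subsec:small}.

\begin{pro}\label{pro:small}
If $k\leq8$, then $\psi_{m,k}$ is negligible. If $k\leq17$ and $(m,k)\neq(10,17)$, then $\mu(\psi_{m,k})=0$.
\end{pro}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The subalgebras $A_0$ of $\Fp^n$ correspond to the set partitions $\Pi$ of $[n]$. The idempotents of $A_0$ split a filtration into connected ones, as in Liu's decomposition of subrings into irreducible ones \cite{Liu}. Hence
$$\phi_{17}(\Fp^n)=\sum_\Pi\ \sum_{\sum_Bk_B=17}\ \prod_{B\in\Pi}\psi_{|B|,k_B}(p).$$
In each product at most one factor has $k_B\geq9$. By Proposition~\ref{pro:small} and Lemma~\ref{lem:mu}(1), $\mu$ vanishes on the product unless one factor is $\psi_{10,17}$. In that case all other blocks have colength $0$, so they are singletons. Therefore
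$$\mu(\phi_{17}(\Fp^n))=\binom{n}{10}\mu(\psi_{10,17})=\binom{n}{10}\mu(\phi_{17}(\Fp^{10})).$$
This is nonzero, by Proposition~\ref{pro:ten}.

By Lemmas~\ref{lem:mu}(1) and~\ref{lem:torus}, there is no number field $L$ such that $a_{p^{17}}(\Z^n)$ is negligible on the primes that split completely in~$L$. So it is not finitely uniform on any such set of primes. Finally, $a_{p^{17}}(\mcO_K)=a_{p^{17}}(\Z^n)$ whenever $p$ splits completely in the field $K$ of degree~$n$.
\end{proof}

\subsection{Filtrations of small colength}\label{subsec:small}
In this section, dimensions of varieties are computed over $F=\ol\Q$. We put $A=F^m$ and write $\perp$ for orthogonality under the trace form. The first lemma adapts the classical description of linear spaces on an intersection of two quadrics; cf.~\cite{Reid}.

\begin{lem}\label{lem:Z}
Let $Z$ be the variety of pairs $(U,W)$ of subspaces of $A$ such that $1\in U$, $\dim U=d$, $\dim W=2$, $W\perp U^2$, and $W$ contains a unit. Then $\dim Z\leq6$ for $(m,d)=(8,4)$, and $\dim Z\leq9$ for $(m,d)\in\{(9,4),(10,5)\}$.
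\end{lem}
\begin{proof}
Write $W=v^2\la1,\theta\ra$, with $v$ a unit and $\theta\notin F$. The choices of $(v,\theta)$ form a $4$-dimensional family. The subspace $U'=vU$ contains $v$ and satisfies $U'+\theta U'\subseteq U'^\perp$. Let $J$ be the variety of all pairs $(\theta,U')$ satisfying this inclusion, with $\theta\notin F$ and $\dim U'=d$. Then $\dim Z\leq\dim J+d-4$.

Fix $\theta$, with eigenspaces of dimensions $m_1,\dots,m_j$, where $j\geq2$. Let $U_0$ be the largest $\theta$-stable subspace of~$U'$. We claim that $U_0$ is a sum of maximal isotropic subspaces of the eigenspaces, and that it determines $U'$ up to finitely many choices.

If $m=2d$, then $U'=U'^\perp=U_0$. The claim follows, and all $m_i$ are even. Let $m=2d+1$ and put $s=\dim U'/U_0$. The claim is clear for $s=0$, so let $s\geq1$. Since $\dim(U'+\theta U')/U'\leq1$, each step in the chain
$$U'\supseteq U'\cap\theta^{-1}U'\supseteq U'\cap\theta^{-1}U'\cap\theta^{-2}U'\supseteq\cdots$$
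of intersections of preimages has codimension at most~$1$. Hence $U'=U_0\oplus\la y,\theta y,\dots,\theta^{s-1}y\ra$ for some $y$, and $\theta^sy$ spans the nonsingular line $U'^\perp/U'$. It follows that $\Tr(\theta^iy^2)$ vanishes for $i<2s$ but not for $i=2s$.

The Gram matrix of $y,\theta y,\dots,\theta^{2s}y$ is therefore nonsingular, so these vectors form a basis of $U_0^\perp/U_0$. Thus $\theta$ has simple eigenvalues on this space, which gives the first part of the claim. Write $y$ in an orthonormal eigenbasis of $U_0^\perp/U_0$. The $2s$ vanishing conditions form a Vandermonde system, which determines the squares of the $2s+1$ coordinates up to a common scalar. This gives the second part.

The variety of maximal isotropic subspaces of a nonsingular quadratic space of dimension $1,\dots,8$ has dimension $o=0,0,1,1,3,3,6,6$, respectively. All $m_i$ are at most~$8$. Allowing one parameter for each eigenvalue, we see that $\dim J$ is at most the maximum of $\sum_i(1+o(m_i))$. We have $1+o(m_i)\leq m_i$, with strict inequality for even~$m_i$. Hence $\dim J\leq9$ for $m=9$, and $\dim J\leq m-2$ for even~$m$.
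\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:small}]
The case $m=1$ is trivial. Let $X$ be the variety of connected filtrations of $A$ of a fixed type $\lambda=(\lambda_1,\dots,\lambda_r)$ and of colength~$k$. It suffices to prove the two assertions for each~$X$. By Lemma~\ref{lem:oneform} we may assume that $\lambda_2\geq2$.

Let $S\subseteq[m]$ be the union of the supports of the elements of $W_2$, and let $X^\circ\subseteq X$ be the open set on which $S=[m]$. We prove the assertions for both $X$ and $X^\circ$, by induction on~$m$.

Suppose that $S\neq[m]$. The images $A_i'$ of the $A_i$ in $F^S$ form a connected filtration of colength less than $k$, with the same space $W_2$, now of full support. For $i\geq2$ the space $A_i$ is the preimage of $A_i'$. The space $A_1$ may be any subspace of the given dimension that contains $1$ and has image~$A_1'$. Over $\Fp$, the number of such subspaces is a polynomial in~$p$. By induction, the assertions hold for $X\setminus X^\circ$. So it is enough to prove them for either one of $X$ and~$X^\circ$.

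Put $d=\dim A_1$ and $b=\sum_{i\geq2}\lambda_i\geq2$, so that
\begin{equation}\label{equ:budget}
k=2m-1-d+b.
\end{equation}
We may assume that $X^\circ\neq\varnothing$. On $X^\circ$ the space $W_2$ contains a unit, so $2d\leq m$ by Lemma~\ref{lem:rank}. Hence $k\geq(3m+2)/2$.

If $k\leq8$, then $m\in\{3,4\}$. For $m=3$, the variety $X$ is isomorphic to a closed subvariety of~$\PP^1$. For $m=4$, the type is $(3,2)$, $(2,2)$ or $(2,2,1)$. The first is covered by Lemma~\ref{lem:oneform}. In the other two, $A_1=A_2$ is one of finitely many subalgebras, so $X$ is closed in a finite disjoint union of projective lines. In all these cases $|X(\Fp)|$ is negligible.

We turn to the second assertion. Here $m\leq9$, or else $m=10$ and $\lambda=(5,2)$. By Lemma~\ref{lem:mu}(2), it suffices to show that $X$ or $X^\circ$ has dimension at most~$10$. This holds for $m\leq6$, since $X$ lies in a flag variety of $A/\la1\ra$. It holds for $m=10$ by Lemma~\ref{lem:Z}. So let $7\leq m\leq9$. By \eqref{equ:budget},
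$$b\leq18+d-2m.$$

We use two further observations. First, we may \emph{forget} one term $A_i$ with $2i>r$ before estimating the dimension. Indeed, once the other terms are fixed, the conditions on $A_i$ say that it lies between two given subspaces. So $|X(\Fp)|$ is a $\Z[p]$-linear combination of the point counts of strata of the image of the forgetful map. Secondly, positive integers with sum at most $5$ take at most two distinct values. Flags with these dimensions in a $4$-dimensional space therefore depend on at most $5$ parameters.

\medskip
\emph{Case $d=1$.} Here $b\leq5$, so $\lambda_4\leq1$, and Lemma~\ref{lem:oneform} applies with $j\geq2$.

\medskip
\emph{Case $d=2$.} Write $A_1=\la1,x\ra$, and let $j$ be the number of distinct coordinates of~$x$. Then $A_1$ depends on $j-2$ parameters, and $\dim A_1^i=\min(i+1,j)$. If $r=2$, we forget $A_2$ and are done. Otherwise $b\geq3$, so $m\leq8$.

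If $m=7$, forget $A_r$. The spaces $W_2,\dots,W_{r-1}$ form a flag in $(A_1^2)^\perp$, and their dimensions have sum at most~$5$. This gives at most $5+5$ parameters for $j\geq3$, and at most $0+10$ for $j=2$.

If $m=8$ and $r=3$, forget $A_2$. The space $W_3\subseteq(A_1^3)^\perp$ has dimension at most~$2$. This gives at most $(j-2)+2(6-\min(4,j))\leq10$ parameters.

There remains $m=8$ with $\lambda=(6,2,1,1)$. Write $W_3=W_4=\la w\ra$. The pairs $(A_1,W_3)$ depend on at most $(j-2)+(7-\min(4,j))\leq9$ parameters. If $xw\notin\la w\ra$, they determine $W_2=\la w,xw\ra$. Otherwise $w$ has trace zero and is supported on one level set of $x$, of size at most $9-j$. The pairs then depend on at most $(j-2)+(7-j)=5$ parameters, and the line $W_2/W_3\subseteq W_1/W_3$ on at most $4$ more.

\medskip
\emph{Case $d=3$.} The space $A_1$ corresponds to $m$ points spanning the affine plane, up to the free action of the $6$-dimensional affine group. The number $h=\dim A_1^2$ is the number of conditions that they impose on conics. Let $G_h$ be the corresponding stratum of the Grassmannian of all $A_1$, which has dimension $2m-6$.

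On $G_5$ the points lie on a conic. On $G_4$ they lie on two independent conics, so they occupy at most four positions or lie in the union of a line and a point. On $G_3$ the space $A_1$ is a subalgebra. Hence
$$\dim G_5\leq m-1,\qquad\dim G_4\leq m-3,\qquad\dim G_3=0.$$
Thus $\mu$ vanishes on these three strata. It vanishes on the Grassmannian, and hence also on $G_6$. By \eqref{equ:N} this settles the case $r=2$.

Let $r\geq3$. The spaces $W_2,\dots,W_r$ form a flag in a space of dimension $m-h\geq2$. For $m=7$ and $h=5,4,3$ we get at most $6+1$, $4+3$ and $0+6$ parameters.

For $m=8$ we have $b\leq5$. Moreover $A_1^3\neq A$. This confines $A_1$ to a proper closed subset, since eight general points impose independent conditions on cubics. For $h=6,5,4,3$ we get at most $9+1$, $7+3$, $5+5$ and $0+10$ parameters.

For $m=9$ we have $\lambda=(6,2,1)$. Forget $A_2$, write $W_3=\la w\ra$, and let $s\geq2$ be the size of the support of~$w$. Since $wA_1\subseteq W_2$ has dimension at most $2$, the $s$ points in the support are collinear. Say they occupy $j$ distinct positions. If $j=1$, then $A_1$ depends on at most $14-2s$ parameters and $W_3$ on $s-2$, for a total of $12-s\leq10$. If $j\geq2$, then $A_1$ depends on at most $14-2s+j$ parameters. As $w\perp A_1^3$, we have $s>\min(4,j)$, and $W_3$ depends on $s-1-\min(4,j)$ parameters. The total is at most $13-s+j-\min(4,j)$. This is at most $10$, because $s\geq3$ and $s\geq j$.

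\medskip
\emph{Case $d=4$.} Here $m\in\{8,9\}$. Stratify $X^\circ$ by $c=\dim(A_1^2)^\perp$, so that $2\leq c\leq m-4$. A general plane in $(A_1^2)^\perp$ contains a unit. With $Z$ as in Lemma~\ref{lem:Z}, the space $A_1$ therefore depends on at most $\dim Z-2(c-2)$ parameters. The spaces $W_2,\dots,W_r$ form a flag in a space of dimension~$c$.

For $m=8$ and $c=2,3,4$ we get at most $6+1$, $4+3$ and $2+6$ parameters. For $m=9$ we have $b\leq4$, and for $c=2,3,4$ we get at most $9+1$, $7+3$ and $5+5$. Finally, if $m=9$ and $c=5$, then $A_1$ is a subalgebra, and we get at most $0+10$.
\end{proof}

\end{document}
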